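\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mB}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Optimal time for the global controllability of defocusing semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

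\begin{document}
\maketitle

\begin{abstract}
We prove that the equation $\partial_t^2 y-\partial_x^2 y+f(y)=0$ on $(0,1)$, controlled at one end, is globally exactly controllable in the energy space at every time $T>2$ when $f$ is defocusing and behaves like a power at infinity, for example $f(y)=y^3$. The optimal time is thus the one of the linear equation, whatever the size of the data. Whether any control time independent of the data exists is a question going back to Zuazua. For superlinear powers, we also show that the controllability fails at $T=2$. In dimensions two and three, we obtain the global controllability for energy subcritical nonlinearities, with controls on the whole boundary, at every time larger than the diameter of a ball containing the domain. The controls send tall and thin pulses along characteristics. Through the nonlinearity, a finite hierarchy of such pulses reproduces an internal control.
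\end{abstract}

\noindent{\bf AMS}: 35L05, 35L50, 35L71, 93B05, 93C20.

\section{Introduction}

The time needed to control a linear hyperbolic system on an interval is governed by its speeds of propagation. For systems $\partial_t w=\Sigma(x)\partial_x w+\gamma C(x)w$ with controls on one side, Coron and Nguyen \cite{CN19} found the optimal time $T_{opt}$ under generic assumptions. It is now known that, for a generic boundary condition on the other side, every $T>T_{opt}$ suffices however large the zero-order term is \cite{CN21,HO21}; see \cite{HO26} for a survey. For nonlinear systems, results at such times are local as a rule \cite{Li10,CN20}. In this paper, we ask whether the optimal time persists for {\it large data} when the lower-order term is {\it superlinear}. We study the basic model for this question,
\begin{equation}\label{Sys}
\partial_t^2 y(t,x)-\partial_x^2 y(t,x)+f\big(y(t,x)\big)=0 \mbox{ for } (t,x)\in(0,T)\times(0,1),
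\end{equation}
with a fixed end and a controlled end:
\begin{equation}\label{bdry}
y(t,0)=0 \quad\mbox{and}\quad y(t,1)=U(t) \mbox{ for } t\in(0,T).
\end{equation}
In the variables $w_1=\partial_ty-\partial_xy$ and $w_2=\partial_ty+\partial_xy$, the principal part is the system of \cite{CN19} with $\Sigma=\mbox{diag}(-1,1)$ and $w_1(t,0)=-w_2(t,0)$. Its optimal time is
$$
T_{opt}=2.
$$

We assume throughout that $f\in C^1(\mR)$, that $f(0)=0$, and that $f$ is {\it defocusing}, i.e.,
\begin{equation}\label{cond-f1}
sf(s)>0 \mbox{ for large } |s|.
\end{equation}
We also assume that, for some $1\le p<+\infty$,
\begin{equation}\label{cond-f2}
\lim_{|s|\to+\infty}\frac{sf'(s)}{f(s)}=p \quad\mbox{and}\quad \lim_{s\to+\infty}\frac{f(-s)}{f(s)}=-1 .
\end{equation}
Examples are $|s|^{p-1}s$, $s\ln^q(2+s^2)$ for any $q>0$, and all polynomials of odd degree which vanish at $0$ and have a positive leading coefficient.

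The state $(y,\partial_ty)(t,\cdot)$ lies in
$$
\cH:=\big\{(y_0,y_1)\in H^1(0,1)\times L^2(0,1);\ y_0(0)=0\big\}.
$$
We say that \eqref{Sys}--\eqref{bdry} is {\it globally exactly controllable} at the time $T$ if, for all $Y_0,Y_1\in\cH$, there are a control $U\in H^1(0,T)$ and a solution with $(y,\partial_ty)\in C([0,T];\cH)$ whose state is $Y_0$ at $t=0$ and $Y_1$ at $t=T$. Our first result is

\begin{theorem}\label{thm1}
Assume \eqref{cond-f1} and \eqref{cond-f2}. Then \eqref{Sys}--\eqref{bdry} is globally exactly controllable at every time $T>T_{opt}$.
\end{theorem}

The proof is completed in Section~\ref{sect-thm1}. The condition on $T$ cannot be relaxed:

\begin{proposition}\label{pro-opt}
Assume \eqref{cond-f1}. Some $Y_0\in\cH$ cannot be steered to $0$ at the time $T$ in each of the following cases:
\begin{enumerate}
\item $T<T_{opt}$;
\item $T=T_{opt}$ and $f(s)=|s|^{p-1}s$ with $p>1$.
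\end{enumerate}
\end{proposition}

Hence, for $f(s)=|s|^{p-1}s$ with $p>1$, the global exact controllability holds if and only if $T>2$.

The method also works in higher dimensions. We write $\Box=\partial_t^2-\Delta$.

\begin{theorem}\label{thm2}
Let $d\in\{2,3\}$, let $\Omega\subset\mR^d$ be a Lipschitz domain contained in a ball of radius $R$, and let $T>2R$. Assume \eqref{cond-f1} and \eqref{cond-f2}, with $p<5$ if $d=3$. For all $Y_0,Y_1\in H^1(\Omega)\times L^2(\Omega)$, there exists $y\in C([0,T];H^1(\Omega))\cap C^1([0,T];L^2(\Omega))$, with $y\in L^5(0,T;L^{10}(\Omega))$ if $d=3$, such that
$$
\Box y+f(y)=0 \mbox{ in } (0,T)\times\Omega,\qquad (y,\partial_ty)(0,\cdot)=Y_0,\qquad (y,\partial_ty)(T,\cdot)=Y_1 .
$$
\end{theorem}

Here the control is the trace of $y$ on $(0,T)\times\partial\Omega$. The time $2R$ is optimal when $\Omega$ is the ball; see Remark~\ref{rem-ball}.

\begin{remark}\label{rem-internal}
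Theorem~\ref{thm2} also gives internal controls. Let $\Omega$ be smooth, let $\omega$ be a neighborhood of $\partial\Omega$ in $\Omega$, and let $Y_0,Y_1\in H^1_0\times L^2$. Let $\tilde y$ be obtained by gluing, with a cut-off in time, the two free Dirichlet waves with the states $Y_0$ at $t=0$ and $Y_1$ at $t=T$. If $d=3$, then $\tilde y\in L^5(L^{10})$ by \cite{BLP08}. Take $\eta\in C_c^\infty(\Omega)$ equal to $1$ near $\Omega\setminus\omega$. Then $\hat y=\eta y+(1-\eta)\tilde y$ satisfies the Dirichlet condition and joins $Y_0$ to $Y_1$, and the control $\Box\hat y+f(\hat y)\in L^1(L^2)$ vanishes outside $\omega$.
\end{remark}

Let us explain the idea of the proofs. When $T>T_{opt}$, thin characteristic strips separate the region determined by $Y_0$ from the one determined by $Y_1$. If a source term were allowed in these strips, a cut-off would join $Y_0$ to $Y_1$. We show that such a source can be dispensed with. A wave $w(t-x)$ made of tall and rare pulses can be sent from the boundary. It can be chosen so that $f(w)$ is weakly close to a given function of $t-x$, while the potential created by the pulses is small in $L^1$. It therefore acts as a source which is constant along the characteristics, and it does not spoil the local controllability. Once these sources are available, they can be used to make the height of other pulses vary along the characteristics. This gives sources which are affine along the characteristics, then polynomial, and finally arbitrary.

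We next recall what was known. The global controllability at the time of the linear equation was obtained for globally Lipschitz nonlinearities in the works of Zuazua \cite{Z90} and of Lasiecka and Triggiani \cite{LT91}. In one dimension, Zuazua \cite{Z93} allowed $|f(s)|\le\beta|s|\ln^2|s|$ at infinity with $\beta$ small, and Cannarsa, Komornik, and Loreti \cite{CKL02} improved this by iterated logarithms. Logarithmic conditions in higher dimensions are given in \cite{FYZ07,FLZ19}. These results do not use the sign of $f$. For the focusing sign, faster growth leads to a blow-up which no control can prevent \cite{Z93}. For the defocusing sign there is no blow-up in $t$. However, the classical construction of controls \cite{Russell78,Li10} exchanges the roles of $t$ and $x$, and the equation is focusing as an evolution in $x$.

For defocusing subcritical nonlinearities, Dehman, Lebeau, and Zuazua \cite{DLZ03} proved that any two states can be joined in the geometry of Remark~\ref{rem-internal}, in a time which depends on their size. See Joly and Laurent \cite{JL14} for more general geometries and nonlinearities, and Coron and Tr\'elat \cite{CT06} for the control between steady states in large time. Dehman and Lebeau \cite{DL09} reached the time of the linear equation for data whose low frequencies are small. The question of a control time independent of the data comes from \cite{Z93,DLZ03}. To our knowledge, it was open for every power $p>1$, even in one dimension. Theorems~\ref{thm1} and \ref{thm2} answer it and give the optimal time. They give no estimate of the cost of the control. The critical case $p=5$, $d=3$, and controls on a part of the boundary for $d\ge2$ are not treated.

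\begin{remark}
The step by step enlargement of a space of forces is the method of Agrachev and Sarychev \cite{AS05}, which is related to the saturation of Jurdjevic and Kupka \cite{JK85}; see also \cite{Sh06}. It usually starts from a few Fourier modes acting in the whole domain and gives approximate controllability. Here it starts from the boundary, the role of the time is played by a characteristic variable, and the end states are kept exactly at each step. The use of large auxiliary trajectories is in the spirit of Coron's return method \cite{Coron07}. The creation of a mean field by oscillations is well known in nonlinear geometric optics, see, e.g., \cite{JMR93}.
\end{remark}

Section~\ref{sect-ext} introduces the system with a source and the pulses. In Section~\ref{sect-prop}, both theorems are reduced to two properties of a set of sources. These properties are checked in Section~\ref{sect-thm1} for $d=1$ and in Section~\ref{sect-thm2} for $d=2,3$. Proposition~\ref{pro-opt} is established in Section~\ref{sect-opt}.

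\section{An extended system. Sources and pulses}\label{sect-ext}

For large $|\lambda|$, set $f_\lambda(s):=f(\lambda s)/f(\lambda)$. By \eqref{cond-f2}, we have $(\ln|f|)'(s)=(p+o(1))/s$ at infinity. Integrating this relation and using the second part of \eqref{cond-f2}, we obtain
\begin{equation}\label{f-scale}
|f(\lambda)|\to+\infty \quad\mbox{and}\quad f_\lambda(s)\to|s|^{p-1}s \mbox{ in } C^1_{loc}(\mR\setminus\{0\}) \quad\mbox{as } |\lambda|\to+\infty .
\end{equation}
In the same way, for $A>0$, $\nu>p$, and large $|\lambda|$,
\begin{equation}\label{f-growth}
\sup_{|s|\le A|\lambda|}\big(|f(s)|+|f'(s)|\big)\le C_A|f(\lambda)| \quad\mbox{and}\quad |f'(s)|\le C_\nu(1+|s|)^{\nu-1} \mbox{ for } s\in\mR .
\end{equation}

From now on, the time interval is $J:=(-T/2,T/2)$. We fix $T$, $Y_0$, and $Y_1$ as in Theorem~\ref{thm1} or Theorem~\ref{thm2}, and we use the same letters for corresponding objects in the two settings.

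\medskip
\noindent{\bf The case $d=1$.} Set $\mB:=(-1,1)$, $Q:=J\times(0,1)$, $\eps:=T/2-1$, $\cN:=L^2(Q)$, and
$$
\Gamma:=\big\{(t,x)\in Q;\ |t-x|<\eps \mbox{ or } |t+x|<\eps\big\}.
$$
Let $\cX$ be the space of all $z$ such that $(z,\partial_tz)\in C(\bar J;\cH)$ and $\Box z\in L^2(Q)$. Integration along the characteristics shows that $z(\cdot,1)\in H^1(J)$ for $z\in\cX$. For $\alpha\in L^2(-\eps,\eps)$, extended by $0$, and $e\in C(\bar\mB)$, set
$$
[\alpha,e](t,x):=\alpha(t-x)e(x)-\alpha(t+x)e(-x).
$$

\noindent{\bf The case $d=2,3$.} We extend $Y_0$ and $Y_1$ to compactly supported elements of $H^1(\mR^d)\times L^2(\mR^d)$. It then suffices to treat the ball $\Omega=\mB:=\{|x|<R\}$. Set $Q:=J\times\mB$, $\eps:=(T/2-R)/4$,
$$
\Gamma:=\big\{(t,x)\in Q;\ |t-x_1|<\eps\big\}, \quad\mbox{and}\quad [\alpha,e](t,x):=\alpha(t-x_1)e(x).
$$
Fix $\nu>\max\{p,3\}$, with $\nu<5$ if $d=3$. Set $r:=2$ if $d=2$ and $r:=5/\nu\in(1,2)$ if $d=3$, and
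$$
\cN:=L^r\big(J;L^2(\mB)\big).
$$
Let $\cX$ be the Banach space of all $z\in C(\bar J;H^1(\mR^d))\cap C^1(\bar J;L^2(\mR^d))$ such that $\Box z\in L^r(J;L^2(\mR^d))$. The Sobolev inequality and the Strichartz estimates \cite{GV95} give continuous embeddings
\begin{equation}\label{Str}
\cX\subset L^a\big(J;L^b(\mR^d)\big) \quad\mbox{for}\quad
\left\{\begin{array}{ll}
a=\infty,\ 2\le b<\infty & \mbox{ if } d=2,\\[4pt]
(a,b)=(4,12),\ (5,10),\ (8,8) & \mbox{ if } d=3.
\end{array}\right.
\end{equation}
In particular, $f(z)\in\cN$ for $z\in\cX$.

\medskip
In both cases, let $\cN_\Gamma$ be the closed subspace of the elements of $\cN$ which vanish outside $\Gamma$. For $w\in H^1_0(-\eps,\eps)$ and smooth $e$, we have
\begin{equation}\label{box}
\Box[w,e]=2[w',\partial_1e]-[w,\Delta e],
\end{equation}
where $\partial_1=\partial_{x_1}$. Our main object is the set of sources which allow one to join $Y_0$ to $Y_1$:
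\begin{multline}\label{def-A}
\cA:=\big\{h\in\cN_\Gamma;\ h=\Box z+f(z) \mbox{ in } Q \mbox{ for some } z\in\cX\\
\mbox{whose states at $t=-T/2$ and $t=T/2$ are $Y_0$ and $Y_1$}\big\}.
\end{multline}
Theorems~\ref{thm1} and \ref{thm2} follow once we know that $0\in\cA$.

We now define the pulses. Let $c\in\mR\setminus\{0\}$ and let $I\subset(-\eps,\eps)$ be a compact interval. Set $\lambda_n:=n\,\mbox{sign}(c)$, so that $0<c/f(\lambda_n)<1$ for large $n$. Divide $I$ into $n$ equal intervals. In the middle of each of them, take a closed interval of length $c|I|/(nf(\lambda_n))$, and let $P_n$ be the union of these. Thus
\begin{equation}\label{meas-P}
|f(\lambda_n)|\,|P_n|=|c|\,|I| .
\end{equation}
Choose $w_n\in C_c^\infty(-\eps,\eps)$ such that
\begin{equation}\label{def-w}
|w_n|\le n,\qquad w_n=\lambda_n \mbox{ on } P_n,\qquad |P_n'|\le2^{-n}, \mbox{ where } P_n':=\mbox{supp}\,w_n\setminus P_n .
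\end{equation}
The function $f(\lambda_n)\one_{P_n}-c\one_I$ has mean zero on each of the $n$ intervals. Hence it has a Lipschitz primitive $\beta_n$ supported in $I$:
\begin{equation}\label{def-beta}
\beta_n'=f(\lambda_n)\one_{P_n}-c\one_I \quad\mbox{and}\quad \|\beta_n\|_{L^\infty}\le|c|\,|I|/n .
\end{equation}

\section{Properties of the set of sources}\label{sect-prop}

We start with the cut-off argument mentioned in the introduction.

\begin{lemma}\label{lem-nonempty}
The set $\cA$ is not empty.
\end{lemma}

\begin{proof}
Let $y^0$ and $y^1$ be the solutions of $\Box y+f(y)=0$ with the states $Y_0$ at $t=-T/2$ and $Y_1$ at $t=T/2$, respectively. For $d=1$, we impose \eqref{bdry} with $U$ constant. These solutions exist on $\bar J$, because the energy is conserved and $F(s):=\int_0^sf$ is bounded below. For $d=2,3$, we solve in $\mR^d$. Since $F(s)\ge-Cs^2$ and the growth in \eqref{f-growth} is subcritical, the solutions are global and lie in the spaces of \eqref{Str}; see \cite{GV85,GV95}. They have compact support. In all cases, $y^0,y^1\in\cX$.

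Let $\chi$ be smooth, equal to $1$ on $(-\infty,-\eps/2]$ and to $0$ on $[0,+\infty)$. Set
$$
z=\left\{\begin{array}{ll}
\chi(t+x)\,y^0+\chi(x-t)\,y^1 & \mbox{ if } d=1,\\[4pt]
\chi(t-x_1)\,y^0+\big(1-\chi(t-x_1)\big)\,y^1 & \mbox{ if } d=2,3 .
\end{array}\right.
$$
On each component of $Q\setminus\Gamma$, the function $z$ equals $y^0$, $y^1$, or $0$. Hence $\Box z+f(z)\in\cN_\Gamma$. If $d=1$, then $z$ has the required end states. If $d=2,3$, it has them for $|x|<R+\eps$. We then replace $z$ by $\eta z+(1-\eta)\big(\chi(t)y^0+(1-\chi(t))y^1\big)$, where $\eta\in C_c^\infty(\{|x|<R+\eps\})$ equals $1$ on $\mB$.
\end{proof}

We will prove in Sections~\ref{sect-thm1} and \ref{sect-thm2} that the following two properties hold.

\begin{itemize}
\item[$A_1)$] The set $\cA$ is open in $\cN_\Gamma$.
\item[$A_2)$] Let $h\in\cA$, let $c$, $I$, and $w_n$ be as in Section~\ref{sect-ext}, and let $e$ be a polynomial which is positive on $\bar\mB$. Then
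$$
h+c[\one_I,e^p]+\Box[w_n,e]\in\cA \quad\mbox{for large } n .
$$
\end{itemize}

\begin{lemma}\label{lem-sat}
If $A_1)$ and $A_2)$ hold, then $\cA=\cN_\Gamma$. In particular, $0\in\cA$.
\end{lemma}

\begin{proof}
Set
$$
\cR:=\big\{g\in\cN_\Gamma;\ h+g\in\cA \mbox{ for every } h\in\cA\big\}.
$$
This set contains $0$ and is stable under addition. It is also closed. Indeed, let $g_j\in\cR$ converge to $g$ and let $h\in\cA$. By $A_1)$, $h+(g-g_j)\in\cA$ for large $j$, and adding $g_j$ gives $h+g\in\cA$. It follows that
$$
\cE:=\big\{e\in C(\bar\mB);\ [\alpha,e]\in\cR \mbox{ for every } \alpha\in L^2(-\eps,\eps)\big\}
$$
is a closed linear subspace of $C(\bar\mB)$. We claim that, for a polynomial $e$ which is positive on $\bar\mB$,
\begin{equation}\label{rule}
\partial_1e\in\cE \mbox{ and } \Delta e\in\cE \quad\Longrightarrow\quad e^p\in\cE .
\end{equation}
Under the assumption of \eqref{rule}, we have $-\Box[w_n,e]\in\cR$ for every $n$ by \eqref{box}. Adding this to the element of $\cA$ given by $A_2)$, we get $h+c[\one_I,e^p]\in\cA$ for every $h\in\cA$. Thus $c[\one_I,e^p]\in\cR$ for all $c$ and $I$. Since step functions are dense in $L^2(-\eps,\eps)$, the claim follows.

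Taking $e=1$ in \eqref{rule} gives $1\in\cE$. Suppose that $\cE$ contains the polynomials of degree less than $j$, and let $P$ be a polynomial of degree $j$. For small $\delta>0$, we can apply \eqref{rule} to $e=1+\delta P$. Therefore
$$
P=\lim_{\delta\to0}\frac{(1+\delta P)^p-1}{p\,\delta}\in\cE .
$$
By induction and the Weierstrass theorem, $\cE=C(\bar\mB)$.

Finite sums of functions $[\alpha,e]$ are dense in $L^2(\Gamma)$, and hence in $\cN_\Gamma$. For $d=1$, one sees this by taking $e$ supported in $x>0$ or in $x<0$, which treats the two strips separately. Consequently $\cR=\cN_\Gamma$, and we conclude by Lemma~\ref{lem-nonempty}.
\end{proof}

\begin{remark}
The term $\Box[w_n,e]$ in $A_2)$ is in general very large, and so is the corresponding trajectory. This causes no difficulty. The index $n$ is fixed before this term is removed by means of other pulses, and no uniformity with respect to $h$ is required in $A_1)$ or $A_2)$.
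\end{remark}

\section{Global controllability in one dimension - Proof of Theorem~\ref{thm1}}\label{sect-thm1}

In this section, $d=1$. Fix $h\in\cA$ and a corresponding $z$ in \eqref{def-A}. The regions determined by the two end states are the triangles
$$
D_0:=\big\{(t,x)\in\bar Q;\ t+x\le-\eps\big\} \quad\mbox{and}\quad D_1:=\big\{(t,x)\in\bar Q;\ t-x\ge\eps\big\}.
$$
They do not meet $\Gamma$. An element of $\cX$ which vanishes on $D_0\cup D_1$ has zero states at $t=\pm T/2$. For $G\in L^1(Q)$, extended by $0$, set
\begin{equation}\label{def-I}
\cI G(t,x):=-\frac12\int_0^x\int_{t-(x-\xi)}^{t+(x-\xi)}G(\tau,\xi)\,d\tau\,d\xi .
\end{equation}
This function is continuous, vanishes at $x=0$, and satisfies $\Box\cI G=G$ and $\|\cI G\|_{L^\infty}\le\|G\|_{L^1}$. If $G$ vanishes on $D_0\cup D_1$, then so does $\cI G$. Moreover, $\cI$ maps $L^2(Q)$ into $\cX$, since
$$
(\partial_x\pm\partial_t)\cI G(t,x)=-\int_0^xG\big(t\pm(x-\xi),\xi\big)\,d\xi .
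$$

\begin{lemma}\label{lem-1D}
Let $g_n\in\cN_\Gamma$, and let $W_n\in C^\infty(\bar Q)$ vanish at $x=0$ and in $Q\setminus\Gamma$. Set $K:=\|z\|_{L^\infty}+1$. Assume that, for some constant $C_0$ and some functions $q_n\ge0$,
\begin{equation}\label{1D-a}
\sup_{|s|\le K}|f'(s+W_n)|\le C_0+q_n \mbox{ in } Q \quad\mbox{and}\quad \|q_n\|_{L^1(Q)}\to0,
\end{equation}
and that
\begin{equation}\label{1D-b}
\big\|\cI\big(f(z+W_n)-f(z)-g_n\big)\big\|_{L^\infty(Q)}\to0 .
\end{equation}
Then $h+g_n+\Box W_n\in\cA$ for large $n$.
\end{lemma}

\begin{proof}
Fix $\mu>0$ with $C_0\mu^{-2}\le1/4$, and set $\|\phi\|:=\sup_Q\exp(-\mu x)|\phi(t,x)|$. Consider the set of all $\phi\in C(\bar Q)$ which vanish on $D_0\cup D_1$ and satisfy $\|\phi\|\le\exp(-\mu)$. On this set we have $|\phi|\le1$, and we define
$$
\Psi(\phi):=-\cI\big(f(z+W_n+\phi)-f(z)-g_n\big).
$$
The function $\Psi(\phi)$ vanishes on $D_0\cup D_1$. By \eqref{def-I} and \eqref{1D-a}, for large $n$,
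$$
\|\Psi(\phi)-\Psi(\hat\phi)\|\le\big(C_0\mu^{-2}+\|q_n\|_{L^1}\big)\|\phi-\hat\phi\|\le\tfrac12\|\phi-\hat\phi\| .
$$
By \eqref{1D-b}, $\|\Psi(0)\|\le\exp(-\mu)/2$ for large $n$. Hence $\Psi$ has a fixed point $\phi$, and $\phi\in\cX$. The function $y=z+W_n+\phi\in\cX$ has the same end states as $z$, and $\Box y+f(y)=h+\Box W_n+g_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Lemma~\ref{lem-sat}, it suffices to check $A_1)$ and $A_2)$. Property $A_1)$ follows from Lemma~\ref{lem-1D} with $W_n=0$ and an arbitrary sequence $g_n\to0$ in $\cN_\Gamma$.

For $A_2)$, we take $W_n=[w_n,e]$ and $g_n=c[\one_I,e^p]$. Set $C_0:=\sup_{|s|\le K}|f'(s)|$,
$$
q_n:=\Big(\sup_{|s|\le K}|f'(s+W_n)|-C_0\Big)_+,\quad\mbox{and}\quad H_n:=f(z+W_n)-f(z)-f(\lambda_n)[\one_{P_n},e^p].
$$
We claim that $q_n$ and $H_n$ tend to $0$ in $L^1(Q)$. We split $Q$ into three sets.

\medskip
\noindent $a)$ Neither $t-x$ nor $t+x$ lies in $\mbox{supp}\,w_n$. On this set, $q_n=H_n=0$.

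\medskip
\noindent $b)$ One of $t-x$ and $t+x$ lies in $P_n$ and the other one lies outside $\mbox{supp}\,w_n$. Then $W_n=\pm\lambda_ne(\pm x)$ and $[\one_{P_n},e^p]=\pm e(\pm x)^p$, with the same choice of signs. Since $e>0$ on $\bar\mB$ and $z$ is bounded, \eqref{f-scale} gives
$$
|H_n|=o\big(|f(\lambda_n)|\big) \quad\mbox{and}\quad q_n\le C|f(\lambda_n)|/n,
$$
uniformly on this set. Its measure is at most $2|P_n|$, so its contribution tends to $0$ by \eqref{meas-P}.

\medskip
\noindent $c)$ Both $t-x$ and $t+x$ lie in $P_n$, or one of them lies in $P_n'$. This set has measure at most $C(|f(\lambda_n)|^{-2}+2^{-n})$, and $q_n+|H_n|\le C|f(\lambda_n)|$ on it by \eqref{f-growth}. Its contribution tends to $0$, because $|f(\lambda_n)|$ tends to infinity with at most polynomial growth.

\medskip
The claim is proved, and \eqref{1D-a} holds. By \eqref{def-beta},
$$
f(z+W_n)-f(z)-g_n=H_n+[\beta_n',e^p].
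$$
Computing the integral with respect to $\tau$ in \eqref{def-I}, we get $\|\cI[\beta_n',e^p]\|_{L^\infty}\le C\|\beta_n\|_{L^\infty}\to0$. Thus \eqref{1D-b} holds, and Lemma~\ref{lem-1D} yields $A_2)$.
\end{proof}

\section{On the case $d=2,3$ - Proof of Theorem~\ref{thm2}}\label{sect-thm2}

Fix again $h\in\cA$ and a corresponding $z$. The operator $\cI$ is no longer available, and we replace it by two right inverses of the linearized operator. The first one acts on $\cN$. The second one handles the sources created by the pulses, which are small only in $L^1$ with respect to $t-x_1$.

\subsection{Two right inverses of the linearized operator}

Let $\cX_0$ be the space of the elements of $\cX$ with zero states at $t=\pm T/2$. The operator $\Box$ identifies $\cX_0$ with a closed subspace of $L^r(J;L^2(\mR^d))$, so $\cX_0$ is reflexive and separable. The restriction map $\cX\to L^2(Q)$ is compact. Set
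$$
\cZ:=L^{r\nu}\big(J;L^{2\nu}(\mB)\big),\qquad \cV:=L^{\frac{r\nu}{\nu-1}}\big(J;L^{\frac{2\nu}{\nu-1}}(\mB)\big),\qquad V:=f'(z)\one_Q .
$$
By \eqref{Str}, the restriction map $\cX\to\cZ$ is bounded. By H\"older's inequality, the product is bounded from $\cV\times\cZ$ into $\cN$. By \eqref{f-growth} and dominated convergence, $\phi\mapsto f'(\phi)$ is continuous from $\cZ$ into $\cV$. Hence $\phi\mapsto f(\phi)$ is of class $C^1$ from $\cZ$ into $\cN$, and
\begin{equation}\label{def-N}
N(\phi):=f(z+\phi)-f(z)-V\phi \quad\mbox{satisfies}\quad \|N(\phi)\|_\cN=o(\|\phi\|_\cZ) \mbox{ as } \|\phi\|_\cZ\to0 .
\end{equation}
We also deduce from \eqref{f-growth} and \eqref{Str} that
\begin{equation}\label{pro-V}
V\in L^2(Q)\cap L^r\big(J;L^q(\mB)\big),
\end{equation}
where $q=4$ if $d=2$ and $q=12/(\nu-1)$ if $d=3$. In both cases, $q>d$.

Set $\mB':=\{|x|<R+\eps\}$ and $\mB'':=\{|x|<R+\eps/2\}$. We use two known results.

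\medskip
\noindent{\it Linear controllability} (\cite[Chapter VII]{Lions88}; see also \cite{BLR92}). Since $T>2(R+\eps)$, the linear wave equation in $\mB'$ with the Dirichlet condition is exactly controllable in $H^1_0\times L^2$ on $J$, with controls in $L^2(J\times(\mB'\setminus\mB''))$ which depend linearly and continuously on the data. Equivalently, the $L^2\times H^{-1}$ norm of the state of a free Dirichlet wave is bounded by a constant times the norm of this wave in $L^2(J\times(\mB'\setminus\mB''))$.

\medskip
\noindent{\it Unique continuation} (\cite{KT05}; see also \cite{DSF05}). Let $\psi\in H^1_{loc}$ solve $\Box\psi+V\psi=0$ in an open subset of $\mR^{1+d}$, with $V\in L^{(d+1)/2}_{loc}$. Let the level surface $\{\varphi=\varphi(X)\}$ of a smooth function $\varphi$ be strongly pseudoconvex at a point $X$. If $\psi=0$ in $\{\varphi>\varphi(X)\}$ near $X$, then $\psi=0$ near $X$. This applies to $\varphi=|x|^2-\kappa t^2$, with $0<\kappa<1$, at each point where $\varphi>0$.

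\begin{lemma}\label{lem-L}
There is a bounded linear operator $\cL:\cN\to\cX_0$ such that $(\Box+V)\cL G=G$ in $Q$.
\end{lemma}

\begin{proof}
Given $G\in\cN$, solve the Dirichlet problem in $\mB'$ with zero initial state, with the source $G$, and with a control which brings the final state to $0$. Multiplying the solution by a cut-off function which equals $1$ on $\mB$, we obtain a bounded linear operator $\cL_0:\cN\to\cX_0$ with $\Box\cL_0G=G$ in $Q$.

Since $V$ is a limit in $\cV$ of bounded functions, $\phi\mapsto V\phi$ is compact from $\cX_0$ into $\cN$. Thus $(\Box+V)\cL_0=\mbox{Id}+V\cL_0$ is a Fredholm operator on $\cN$. Consequently, $\Box+V:\cX_0\to\cN$ has a bounded linear right inverse on a closed subspace of finite codimension, and it remains to prove that its range is dense.

Let $\psi\in L^{r'}(J;L^2(\mB))$, where $1/r+1/r'=1$, annihilate the range. Extend $\psi$ by $0$ for $x\notin\mB$. Since $C_c^\infty(J\times\mR^d)\subset\cX_0$, we have
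$$
\Box\psi+V\psi=0 \mbox{ in } J\times\mR^d .
$$

We first show that $\psi$ has finite energy. For $v\in L^1(J;L^2)$ supported in a compact subset of $\mB''$ with respect to $x$, the observability estimate above and Duhamel's formula give, after a regularization in $x$,
$$
\|(v,\partial_tv)\|_{L^\infty(L^2\times H^{-1})}\le C\|\Box v\|_{L^1(H^{-1})} .
$$
We apply this to $\psi$ and to $\psi(t,x+a)-\psi(t,x)$ with $|a|<\eps/4$. For $0<\theta<1$, we integrate the squares against $|a|^{-d-2\theta}da$ and use Minkowski's inequality. For $\theta=1$, we use difference quotients. This yields
\begin{equation}\label{reg}
\|(\psi,\partial_t\psi)\|_{L^\infty(H^\theta\times H^{\theta-1})}\le C\|V\psi\|_{L^1(H^{\theta-1})} \quad\mbox{for } 0<\theta\le1,
\end{equation}
whenever the right-hand side is finite. Set $\sigma:=d/q<1$. By the Sobolev inequality, the product is bounded from $L^q\times H^s$ into $H^{s-\sigma}$ for $0\le s\le\sigma$. For such $s$, \eqref{pro-V} and \eqref{reg} show that $\psi\in L^{r'}(H^s)$ implies $\psi\in L^\infty(H^{s+1-\sigma})$. Starting from $s=0$, we reach $s=\sigma$ in finitely many steps. Hence $V\psi\in L^1(L^2)$ and $(\psi,\partial_t\psi)\in C(\bar J;H^1\times L^2)$.

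Now choose $\kappa\in(4R^2/T^2,1)$. The function $\varphi=|x|^2-\kappa t^2$ is negative on $\{\pm T/2\}\times\bar\mB$. If it were positive somewhere on the support of $\psi$, it would reach a positive maximum on this support at a point with $t\in J$. This contradicts the unique continuation. Thus $\psi(t,x)=0$ for $|x|>|t|$, and the state of $\psi$ at $t=0$ is zero. Since $\|V\psi\|_{L^2}\le C\|V\|_{L^q}\|\psi\|_{H^1}$ at almost every time, the energy estimate and Gronwall's lemma give $\psi=0$.
\end{proof}

For a function $\phi(t,x)$, we set $\phi^\sharp(u,x):=\phi(u+x_1,x)$. Thus $u=t-x_1$, and
\begin{equation}\label{box-sharp}
(\Box\phi)^\sharp=2\partial_u\partial_1\phi^\sharp-\Delta\phi^\sharp .
\end{equation}
For $1\le a\le\infty$, let $|\phi|_a$ be the norm of $\phi^\sharp$ in $L^a((-\eps,\eps);H^1(\mB))$, and set
$$
\|\phi\|_\cY:=\|\phi\|_\cZ+|\phi|_\infty .
$$
The flux of the linear energy through a hyperplane $\{t-x_1=u\}$ has the density $\frac12|\nabla_x\phi^\sharp|^2$. The energy identity, the trace inequality, and \eqref{Str} therefore give
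\begin{equation}\label{YX}
\|\phi\|_\cY\le C\|\phi\|_\cX \quad\mbox{for } \phi\in\cX .
\end{equation}

\begin{lemma}\label{lem-M}
There is a linear operator $\cM$, defined for $G\in\cN_\Gamma$ with $|G|_2<\infty$ and with values in $\cX_0$, such that $(\Box+V)\cM G=G$ in $Q$,
$$
\|\cM G\|_\cX\le C|G|_2, \quad\mbox{and}\quad \|\cM G\|_\cY\le C|G|_1 .
$$
\end{lemma}

\begin{proof}
Using a fixed extension operator, extend $G^\sharp(u,\cdot)$ to an element of $H^1(\mR^d)$ supported in $\mB'$. Let $\phi$ be the solution of $\Box\phi=G$ in $\mR^{1+d}$ which vanishes for $t\le-T/2$. It vanishes for $u<-\eps$, and for $t\le T/2$ it is supported in a fixed compact set.

Assume first that the extension is smooth. Set $v=\phi^\sharp$ and $\Pi_u:=\{x\in\mR^d;\ x_1<T/2-u\}$. Multiplying \eqref{box-sharp} by $\partial_1v$ and integrating over $\Pi_u$, we obtain
$$
\frac{d}{du}\int_{\Pi_u}|\partial_1v|^2+\frac12\int_{\partial\Pi_u}|\nabla v|^2=\int_{\Pi_u}G^\sharp\,\partial_1v .
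$$
The same identity holds for the derivatives of $v$ and $G^\sharp$ with respect to $x$. Hence
\begin{equation}\label{null-est}
\|\partial_1v(u,\cdot)\|_{H^1(\Pi_u)}\le C|G|_1 \quad\mbox{for almost every } u .
\end{equation}
By approximation, this holds without the smoothness assumption. Integrating with respect to $x_1$, we bound by $C|G|_1$ both the norm of $v(u,\cdot)$ in $H^1(\Pi_u)$ and, for each $x_1<T/2-u$, the norm of $v(u,x_1,\cdot)$ in $H^1(\mR^{d-1})$. Note that $d-1\le2$ and that $\mB'\subset\Pi_u$ for $u\le2\eps$. It follows that, for every $2\le b<\infty$,
\begin{equation}\label{null-est2}
\|v(u,\cdot)\|_{H^1(\mB)}+\|v(u,\cdot)\|_{L^b(\mB)}\le C_b|G|_1 \quad\mbox{for almost every } u\le2\eps .
\end{equation}

Let $\chi$ be smooth, equal to $1$ on $(-\infty,\eps]$ and to $0$ on $[2\eps,+\infty)$, and let $\eta\in C_c^\infty(\mB')$ equal $1$ on $\mB$. Set $\cP G:=\chi(t-x_1)\eta(x)\phi$. This function vanishes for $|t|\ge R+3\eps$. By the usual energy estimate, $\cP G\in\cX_0$ and $\|\cP G\|_\cX\le C|G|_2$. By \eqref{null-est2}, $\|\cP G\|_\cY\le C|G|_1$. In $Q$, \eqref{box-sharp} gives $(\Box\cP G-G)^\sharp=2\chi'(u)\partial_1v$. Using \eqref{null-est} and $V\in\cV$, we get
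$$
\|(\Box+V)\cP G-G\|_\cN\le C|G|_1 .
$$
By Lemma~\ref{lem-L} and \eqref{YX}, the operator $\cM G:=\cP G-\cL\big((\Box+V)\cP G-G\big)$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

By Lemma~\ref{lem-sat}, it suffices to check $A_1)$ and $A_2)$. The map
$$
G\mapsto\Box(z+\cL G)+f(z+\cL G)
$$
is of class $C^1$ from $\cN$ into $\cN$. It sends $0$ to $h$, and its derivative at $0$ is the identity. The inverse function theorem gives $A_1)$.

We now prove $A_2)$. Let $E$ be a smooth function on $\bar\mB$ such that $2\partial_1E=e^p$. We extend $e$ and $E$ from $\bar\mB$ to elements of $C_c^\infty(\mB')$, so that
$$
W_n:=[w_n,e] \quad\mbox{and}\quad K_n:=[\beta_n,E]
$$
belong to $\cX_0$. By \eqref{box} and \eqref{def-beta}, we have in $Q$
\begin{equation}\label{corr}
(\Box+V)K_n=[\beta_n',e^p]-S_n, \quad\mbox{with}\quad \|K_n\|_\cY+\|S_n\|_\cN\to0,
\end{equation}
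where $S_n:=[\beta_n,\Delta E]-VK_n$.

\medskip
\noindent{\it Step 1: Decomposition of the nonlinear term.} Let $\vartheta_n(s)$ be the projection of $s\in\mR$ onto the interval $[-ne_0,ne_0]$, where $e_0:=\frac12\min_{\bar\mB}e$. For $\phi\in\cX_0$ with $\|\phi\|_\cY\le1$, set $\zeta:=z+\phi$ and, in $Q$,
$$
G_n(\phi):=\one_{P_n}(t-x_1)\Big(f\big(\vartheta_n(\zeta)+\lambda_ne\big)-f(\lambda_n)e^p\Big).
$$
Define $H_n(\phi)$ by
\begin{equation}\label{decomp}
f(\zeta+W_n)=f(\zeta)+f(\lambda_n)[\one_{P_n},e^p]+G_n(\phi)+H_n(\phi).
\end{equation}
We claim that there is a sequence $\delta_n\to0$, independent of $\phi$, such that
\begin{equation}\label{GH}
|G_n(\phi)|_1\le\delta_n,\qquad |G_n(\phi)|_2\le C|f(\lambda_n)|,\qquad \|H_n(\phi)\|_\cN\le\delta_n+C\|\phi\|_\cZ^\nu .
\end{equation}

Set $b_n:=\vartheta_n(\zeta)/\lambda_n$. Then $|b_n|\le e_0$ pointwise, and $\|b_n^\sharp(u,\cdot)\|_{H^1(\mB)}\le C/n$ for almost every $u\in(-\eps,\eps)$ by \eqref{YX}. For $u\in P_n$, we have
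$$
G_n(\phi)^\sharp=f(\lambda_n)\big(f_{\lambda_n}(e+b_n^\sharp)-e^p\big).
$$
The values of $e+b_n^\sharp$ stay in a fixed compact subset of $(0,+\infty)$. By \eqref{f-scale}, we thus have pointwise
$$
|f_{\lambda_n}(e+b_n^\sharp)-e^p|+|f_{\lambda_n}'(e+b_n^\sharp)-pe^{p-1}|\le o(1)+C|b_n^\sharp| .
$$
By the chain rule, $f_{\lambda_n}(e+b_n^\sharp)-e^p\to0$ in $H^1(\mB)$, uniformly with respect to $u$ and $\phi$. Together with \eqref{meas-P}, this proves the two estimates on $G_n$.

The function $H_n(\phi)$ vanishes for $u\notin\mbox{supp}\,w_n$. For $u\in P_n$, it equals
$$
\Big(f(\zeta+\lambda_ne)-f\big(\vartheta_n(\zeta)+\lambda_ne\big)\Big)-f(\zeta).
$$
The term in large parentheses is zero unless $|\zeta|\ge ne_0$. Hence $|H_n(\phi)|\le C(1+|\zeta|^\nu)$ for $u\in P_n$. For $u\in P_n'$, we have $|H_n(\phi)|\le C(n^\nu+|\zeta|^\nu)$. Therefore, by \eqref{def-w},
$$
\|H_n(\phi)\|_\cN\le C\big\|(1+|z|^\nu)\one_{\mathrm{supp}\,w_n}(t-x_1)\big\|_\cN+Cn^\nu2^{-n/2}+C\|\phi\|_\cZ^\nu .
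$$
The first term tends to $0$, since $|z|^\nu\in\cN$ and $|\mbox{supp}\,w_n|\to0$. This proves \eqref{GH}.

\medskip
\noindent{\it Step 2: A fixed point.} Define
$$
\Psi_n(\phi):=-K_n-\cL\big(N(\phi)+H_n(\phi)+S_n\big)-\cM G_n(\phi)\in\cX_0 .
$$
Let $\|\phi\|_\cY\le\rho\le1$. By Lemmas~\ref{lem-L} and \ref{lem-M}, and by \eqref{YX}, \eqref{corr}, and \eqref{GH},
$$
\|\Psi_n(\phi)\|_\cY\le C\|N(\phi)\|_\cN+C\rho^\nu+\delta_n',
$$
where $C$ is independent of $n$, $\rho$, and $\phi$, and where $\delta_n'\to0$ is independent of $\rho$ and $\phi$. Using \eqref{def-N}, we fix $\rho$ so small that the sum of the first two terms is at most $\rho/2$. We then fix any $n$ so large that $\delta_n'\le\rho/2$. For this $n$, the same lemmas give a constant $A_n$ such that $\|\Psi_n(\phi)\|_\cX\le A_n$ whenever $\|\phi\|_\cY\le\rho$. Thus $\Psi_n$ maps the set
$$
\big\{\phi\in\cX_0;\ \|\phi\|_\cY\le\rho \mbox{ and } \|\phi\|_\cX\le A_n\big\}
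$$
into itself. This set is convex, and it is compact and metrizable for the weak topology of $\cX_0$.

If $\phi_j\rightharpoonup\phi$ in this set, then $\phi_j\to\phi$ in $L^2(Q)$. Hence $N(\phi_j)$, $H_n(\phi_j)$, and $G_n(\phi_j)$ converge in measure to $N(\phi)$, $H_n(\phi)$, and $G_n(\phi)$. The first two sequences are bounded in the reflexive space $\cN$, and the third one is bounded for the Hilbert norm $|\cdot|_2$. They therefore converge weakly, and $\Psi_n(\phi_j)\rightharpoonup\Psi_n(\phi)$. By the Schauder--Tychonoff theorem, $\Psi_n$ has a fixed point $\phi$.

Applying $\Box+V$ to $\phi=\Psi_n(\phi)$ and using \eqref{def-N} and \eqref{corr}, we obtain
$$
\Box\phi+f(z+\phi)+[\beta_n',e^p]+G_n(\phi)+H_n(\phi)=f(z) \mbox{ in } Q .
$$
By \eqref{def-beta} and \eqref{decomp}, the function $y=z+W_n+\phi\in\cX$ satisfies
$$
\Box y+f(y)=h+c[\one_I,e^p]+\Box W_n \mbox{ in } Q .
$$
It has the same end states as $z$. This proves $A_2)$ and Theorem~\ref{thm2}. \qed

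\section{On the case $T\le T_{opt}$ - Proof of Proposition~\ref{pro-opt}}\label{sect-opt}

We keep the triangles $D_0$ and $D_1$ of Section~\ref{sect-thm1}, where now $\eps=T/2-1\le0$. By the finite speed of propagation, a solution is determined on $D_0$ by its initial state, and it vanishes on $D_1$ if its final state is $0$.

Assume first that $T<2$. For small $x_0>0$, the point $(0,x_0)$ is interior to both triangles. Take a solution with $U=0$ which does not vanish at this point. Its state at $t=-T/2$ cannot be steered to $0$.

Assume next that $T=2$ and $f(s)=|s|^{p-1}s$ with $p>1$. Let $A>0$, and let $\varphi$ be smooth and nondecreasing on $[0,1]$, equal to $0$ near $0$ and to $A$ on $[1/4,1]$. Consider \eqref{Sys} in $D_0=\{0\le x\le-t\le1\}$ with
$$
y(t,0)=0 \quad\mbox{and}\quad y(-x,x)=\varphi(x).
$$
By d'Alembert's formula, this is a Volterra equation with respect to $-t$. It has a solution as long as $y$ stays bounded. The energy identity
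$$
\int_0^{-t}\Big(\tfrac12|\partial_ty|^2+\tfrac12|\partial_xy|^2+F(y)\Big)dx=\int_0^{-t}\Big(\tfrac12|\varphi'|^2+F(\varphi)\Big)dx
$$
shows that the solution exists in all of $D_0$. Let $Y_0\in\cH$ be its state at $t=-1$.

Suppose that a solution $y$ joins $Y_0$ to $0$. In the triangle $\{|t|\le x\le1\}$, we use the coordinates $a=x+t$ and $b=x-t$. Since $y=0$ for $b=0$ and $y=\varphi(b/2)$ for $a=0$, we have
$$
y(a,b)=\varphi(b/2)+\frac14\int_0^a\int_0^b|y|^{p-1}y .
$$
This is a linear Volterra equation for $y$ with the bounded nonnegative kernel $|y|^{p-1}/4$. Hence $y\ge0$, and $y$ is nondecreasing in $a$ and in $b$. The function $M(s):=y(s,s+1/2)$, which is continuous on $[0,3/4]$, therefore satisfies
$$
M(s)\ge A+\frac12\int_0^s(s-\sigma)M(\sigma)^p\,d\sigma .
$$
It is thus bounded below by the solution of $X''=X^p/2$, $X(0)=A$, $X'(0)=0$. This solution blows up at the time $C_pA^{-(p-1)/2}$, and we have a contradiction for large $A$. \qed

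\begin{remark}\label{rem-ball}
The argument for $T<2$ applies to Theorem~\ref{thm2} when $\Omega=\mB$ and $T<2R$. The origin is then interior to the two cones $\{|x|<R-|t\pm T/2|\}$, in which the solution is determined by the initial state and by the final state, respectively.
\end{remark}

\end{document}
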